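\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\sP}{\mathsf P}
\newcommand{\one}{\mathbf 1}

\title{Locality of the Random-Cluster Model on Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the locality of the critical point from Bernoulli percolation to
the random-cluster model with any cluster weight \(q\geq1\). Along a locally
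convergent sequence of transitive graphs of superlinear growth, the wired
critical point is lower semicontinuous and the free critical point is upper
semicontinuous. Both are therefore continuous at every amenable limit, and so
is the critical temperature of the Potts model. For large \(q\), both are
discontinuous at the \(4\)-regular tree. The main step is a finite-size
criterion for monotonic bond and site measures on unimodular transitive
graphs. Its proof replaces independence by noise sensitivity and uses no
structure theory of groups.
\end{abstract}

\begingroup
\footnotesize
\tableofcontents
\endgroup

\section{Introduction and main result}

By a \emph{transitive graph} we mean a simple graph \(G=(V,E)\) that is
infinite, connected and locally finite, and on whose vertices \(\Aut(G)\) acts
transitively. We fix a root \(o\) and write \(B_r(x)\) for the ball of radius
\(r\) about \(x\). The graph is \emph{one-dimensional} if \(|B_r(o)|=O(r)\).

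For \(q\geq1\) and \(0<p<1\), the random-cluster measure of a finite graph
gives a set \(\omega\) of open edges probability proportional to
\[
 \Bigl(\frac p{1-p}\Bigr)^{|\omega|}q^{k(\omega)},
\]
where \(k(\omega)\) is the number of clusters. Exhaust \(G\) by finite sets,
and either delete the complement or contract it to one vertex. The limits are
the free and wired measures \(\phi^{\rm f}_{G,p,q}\) and
\(\phi^{\rm w}_{G,p,q}\); see \cite{Grimmett}. Writing \(K_x\) for the cluster
of \(x\), put
\[
 p_c^{\#}(G,q):=\inf\{p:\phi^{\#}_{G,p,q}(|K_o|=\infty)>0\},
 \qquad \#\in\{{\rm f},{\rm w}\},
\]
with \(\inf\varnothing=1\). One has \(p_c^{\rm w}\leq p_c^{\rm f}\), with
equality if \(G\) is amenable \cite{Jonasson}. For integer \(q\geq2\), the
critical inverse temperature of the \(q\)-state Potts model is
\(-\log(1-p_c^{\rm w})\).

\begin{theorem}[Random-cluster locality]\label{thm:main}
Let \(q\geq1\). Let \(G_n\) be transitive graphs that are not one-dimensional
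and that converge locally to a transitive graph \(G\). Then
\begin{equation}
 p_c^{\rm w}(G,q)\leq\liminf_n p_c^{\rm w}(G_n,q)
 \leq\limsup_n p_c^{\rm f}(G_n,q)\leq p_c^{\rm f}(G,q).      \label{eq:main}
\end{equation}
In particular, if \(G\) is amenable, then both critical points of \(G_n\)
converge to the critical point of \(G\), and for integer \(q\geq2\) the
critical temperatures of the Potts model converge.
\end{theorem}

Local convergence requires that, for each \(r\), the rooted \(r\)-balls of
\(G_n\) and \(G\) be eventually isomorphic. The graphs \(G_n\) need not be
amenable. One-dimensional graphs must be excluded, as the cylinders
\(\mathbb Z\times(\mathbb Z/n\mathbb Z)\) show. At a nonamenable limit,
\eqref{eq:main} cannot in general be improved to continuity of either critical
point.

\begin{proposition}[Failure at a tree]\label{prop:tree}
There are amenable Cayley graphs \(G_n\), not one-dimensional and converging
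to the \(4\)-regular tree, such that for every sufficiently large \(q\) the
first and last inequalities in \eqref{eq:main} are both strict.
\end{proposition}

The substance of Theorem~\ref{thm:main} is its last inequality. On unimodular
graphs we prove it for a wider class of models. Let the set of
\emph{coordinates} \(\cJ\) be \(E\) (bond case) or \(V\) (site case), let
\(I\) be a compact interval, and let \(0<\eta\leq1/2\). A family
\((\mu_p)_{p\in I}\) of \(\Aut(G)\)-invariant probability measures of full
support on \(\{0,1\}^{\cJ}\) is \emph{\(\eta\)-monotonic} if
\begin{equation}
\begin{gathered}
 \eta\leq\mu_p(\omega_i=1\mid\omega_\Lambda=\sigma)\leq1-\eta,\\
 \mu_{p'}(\omega_i=1\mid\omega_\Lambda=\sigma')
 \geq\mu_p(\omega_i=1\mid\omega_\Lambda=\sigma)+\eta(p'-p)
\end{gathered}                                               \label{eq:mono}
\end{equation}
for all \(p\leq p'\) in \(I\), all \(i\in\cJ\), all finite
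\(\Lambda\subseteq\cJ\setminus\{i\}\), and all \(\sigma\leq\sigma'\) in
\(\{0,1\}^\Lambda\). No Markov or mixing property is assumed.

\begin{theorem}[Monotonic finite-size criterion]\label{thm:criterion}
For all \(d\in\mathbb N\) and \(\eta,\theta,\rho>0\) there is \(N_*<\infty\)
with the following property. Let \(G\) be a unimodular transitive graph of
degree at most \(d\) that is not one-dimensional, and let \(\mu\) be an
\(\eta\)-monotonic family on \(G\) indexed by \([p,p+\rho]\). Then
\[
 \mu_p(|K_o|\geq N_*)\geq\theta
 \quad\Longrightarrow\quad
 \mu_{p+\rho}(|K_o|=\infty)>0.
\]
\end{theorem}

\textbf{Configuration convention.} In the site case an edge is open when both
endpoints are open. Clusters are the components of the graph with vertex set
\(V\) and the open edges, so a closed site is a singleton cluster. A function
is \emph{local} if it depends on finitely many coordinates, and
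\emph{Lipschitz} if changing one coordinate changes it by at most one.
Stochastic domination is written \(\preceq\).

\textbf{Invariance convention.} Invariance and unimodularity refer to
\(\Aut(G)\). On a unimodular graph we use the mass-transport principle
\(\sum_yF(o,y)=\sum_yF(y,o)\) for diagonally invariant \(F\geq0\). Cayley
graphs and amenable transitive graphs are unimodular
\cite[Chapter~8]{LyonsPeres}.

Section~2 collects comparison inequalities and proves lower semicontinuity.
Section~3 shows that a single coordinate rarely merges large clusters.
Section~4 contains our substitute for independence: a slightly sprinkled
configuration contains a sample of the original measure whose low-influence
features are almost independent of it. Section~5 treats nonunimodular graphs.
Section~6 turns the estimates of Sections~3 and~4 into long connections.
Section~7 shows that a small increase of the parameter squares the volume over
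which one cluster dominates, which gives Theorem~\ref{thm:criterion}. The key
point there is that distinct clusters of the inner sample are disjoint, so
they supply connections that survive the deletion of many coordinates.
Section~8 deduces Theorem~\ref{thm:main} and Proposition~\ref{prop:tree}.

Locality for Bernoulli percolation was conjectured by Schramm; see
\cite{BNP}. After the cases of exponential growth \cite{HLocality} and
polynomial growth \cite{CMT}, it was proved for bonds by Easo and Hutchcroft
\cite{EH} and for sites by Tran and Nguyen \cite{TN}. These two proofs use
independence off an explored cluster, together with the structure theory of
approximate groups. The case \(q=1\) of Theorem~\ref{thm:main} is the theorem
of \cite{EH}, and Theorem~\ref{thm:criterion} contains upper semicontinuity in
the unimodular case of \cite{TN}. The question for random-cluster models was
raised by Duminil-Copin and Tassion \cite{DCT}. They used the infrared bound
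to treat the Potts model on
\(\mathbb Z^r\times(\mathbb Z/2n\mathbb Z)^{d-r}\) with \(r\geq3\). Bodineau's
slab theorem \cite{Bodineau,Severo} is a related result for \(q=2\) on
\(\mathbb Z^d\).

We take from \cite{EH} the plan of alternating between fast and slow growth,
with a sharp-threshold argument in the first regime and a Hamming-distance
argument in the second. The main new ingredient is the slow-growth step in
Section~7, which needs neither tubes nor conditioning on clusters. Other
borrowed ideas are credited where they occur. Beyond textbook facts, we use two
results on the random-cluster model: sharpness \cite{HExponents} and, in
Section~5 only, the connection inequality from the recent preprint \cite{JLS}.
Theorem~\ref{thm:criterion} uses neither.

\section{Preliminaries and lower semicontinuity}

\subsection{Tilting and concentration}

We use Holley's criterion in the following form \cite[Section~4]{GHM}. Let
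\(\nu,\nu'\) be strictly positive measures on a finite cube, and suppose that
\(\nu(\omega_i=1\mid\sigma)\leq\nu'(\omega_i=1\mid\sigma')\) for every \(i\)
and all configurations \(\sigma\leq\sigma'\) of the other coordinates. Then
\(\nu\preceq\nu'\). If the hypothesis holds with \(\nu'=\nu\), then \(\nu\) is
positively associated.

Let \(\mu\) be \(\eta\)-monotonic. Applying the criterion to finite marginals
shows that \(\mu_p\) is positively associated and increasing in \(p\), and
that \(\mu_p(\,\cdot\mid\omega_\Lambda=\sigma)\) is increasing in \(\sigma\).
Domination of all finite marginals gives a monotone coupling by compactness,
so these comparisons apply to all bounded measurable increasing functions. For
a local function \(F\), let \(\mu_p^F\) be the probability measure
proportional to \(e^F\mu_p\).

\begin{lemma}[Tilting]\label{lem:tilt}
Let \(\gamma>0\) and \(p,p+\gamma\in I\), and let \(F\) be local and
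Lipschitz. If \(|s|\leq\eta\gamma\), then
\(\mu_p^{sF}\preceq\mu_{p+\gamma}\) and
\(\mu_p\preceq\mu_{p+\gamma}^{sF}\). If \(F\) is also increasing, then for
\(u\geq0\),
\begin{equation}
 \mu_p\bigl(F\geq\mu_{p+\gamma}[F]+u\bigr)\leq e^{-\eta\gamma u},
 \qquad
 \mu_{p+\gamma}\bigl(F\leq\mu_p[F]-u\bigr)\leq e^{-\eta\gamma u}.
                                                             \label{eq:conc}
\end{equation}
Moreover, for bounded measurable increasing \(f\), at every interior point of
\(I\) where the derivative exists,
\begin{equation}
 \sum_{i\in\cJ}\Cov_p(f,\omega_i)\leq\frac1\eta\,\frac d{dp}\mu_p[f].
                                                             \label{eq:russo}
\end{equation}
\end{lemma}

\begin{proof}
Take marginals on a finite set containing the support of \(F\). The tilt
changes the logarithm of the conditional odds of one coordinate, given the
others, by at most \(|s|\). It therefore changes the conditional probability
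by at most \(|s|\leq\eta\gamma\). Both dominations follow from
\eqref{eq:mono} and Holley's criterion. For increasing \(F\) and
\(t=\eta\gamma\), they give
\[
 \log\mu_p[e^{tF}]=\int_0^t\mu_p^{sF}[F]\,ds\leq t\mu_{p+\gamma}[F],
 \qquad
 \log\mu_{p+\gamma}[e^{-tF}]=-\int_0^t\mu_{p+\gamma}^{-sF}[F]\,ds
 \leq-t\mu_p[F].
\]
Markov's inequality yields \eqref{eq:conc}. For \eqref{eq:russo}, take
\(F=\sum_{i\in\Lambda}\omega_i\), differentiate
\(\mu_p^{\eta\gamma F}[f]\leq\mu_{p+\gamma}[f]\) at \(\gamma=0\), and let
\(\Lambda\uparrow\cJ\).
\end{proof}

For \(W\subseteq\cJ\), let \(\omega\setminus W\) be \(\omega\) with the
coordinates in \(W\) closed. An increasing event \(A\) holds
\emph{\(k\)-robustly} at \(\omega\) if \(\omega\setminus W\in A\) whenever
\(|W|\leq k\). The next lemma is a form of the Hamming-distance inequality of
Grimmett and Piza \cite{GP}.

\begin{lemma}[Robust events]\label{lem:robust}
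Let \(A\) be an increasing event whose occurrence is always witnessed by
finitely many open coordinates. If \(A\) holds \(k\)-robustly with
\(\mu_p\)-probability at least \(1/2\), and \(p<p+\gamma\in I\), then
\(\mu_{p+\gamma}(A^c)\leq e^{-\eta\gamma k/2}\).
\end{lemma}

\begin{proof}
For finite \(\Lambda\subseteq\cJ\), put
\[
 F_\Lambda(\omega)
 =k\wedge\min\{|W|:\omega\setminus(W\cup\Lambda^c)\notin A\}.
\]
This function is local, increasing and Lipschitz, and it vanishes off \(A\).
By \eqref{eq:conc},
\(\mu_{p+\gamma}(A^c)\leq\exp(-\eta\gamma\mu_p[F_\Lambda])\). It remains to
check that \(F_\Lambda(\omega)\uparrow k\) along an exhaustion when \(A\)
holds \(k\)-robustly at \(\omega\). If not, there are minimizers \(W_\Lambda\)
of size less than \(k\), and a subsequence converges pointwise to a set \(W\)
of size less than \(k\). A finite witness for \(\omega\setminus W\in A\) then
avoids \(W_\Lambda\cup\Lambda^c\) far along the subsequence, which is a
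contradiction.
\end{proof}

\subsection{Random-cluster inputs and lower semicontinuity}

\begin{lemma}[Random-cluster monotonicity]\label{lem:fk}
For \(0<p_1<p_2<1\), the family \((\phi^{\rm f}_{G,p,q})_{p\in[p_1,p_2]}\) is
\(\eta\)-monotonic with \(\eta=\min\{p_1/q,1-p_2\}\).
\end{lemma}

\begin{proof}
In a finite graph, conditioning on \(\omega_\Lambda=\sigma\) gives the
random-cluster measure of a minor. The conditional probability that \(e\) is
open is increasing in \(\sigma\) and lies in \([p/q,p]\). By the FKG
inequality its derivative in \(p\) is
\[
 \frac1{p(1-p)}\sum_{e'}\Cov(\omega_e,\omega_{e'}\mid\sigma)
 \geq\frac{\Var(\omega_e\mid\sigma)}{p(1-p)}\geq\frac1q.
\]
The resulting inequalities \eqref{eq:mono} pass to the limit.
\end{proof}

We quote the following sharpness theorem of Hutchcroft \cite{HExponents},
which builds on \cite{DRT}. It holds for \(q\geq1\), both boundary conditions,
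and every transitive graph.
\begin{itemize}
\item[(S1)] If \(p<p_c^{\#}(G,q)\), then \(|K_o|\) has an exponential tail
under \(\phi^{\#}_{G,p,q}\).
\item[(S2)] If \(p_c^{\#}(G,q)\leq p_1<p_2<1\), then
\(\phi^{\#}_{G,p_2,q}(|K_o|=\infty)\geq c\), where \(c>0\) depends at most on
\(p_1,p_2,q\) and the degree. This is the mean-field lower bound.
\end{itemize}

\begin{lemma}[Lower semicontinuity]\label{lem:lsc}
If \(G_n\to G\), then
\(p_c^{\rm w}(G,q)\leq\liminf_np_c^{\rm w}(G_n,q)\).
\end{lemma}

\begin{proof}
Suppose that \(p_c^{\rm w}(G_n,q)\leq p_1<p_2<1\) for infinitely many \(n\),
and let \(r<R\). For large \(n\), the wired measure of \(B_R(o)\) at \(p_2\)
is the same in \(G_n\) and \(G\), and it dominates the restriction of
\(\phi^{\rm w}_{G_n,p_2,q}\). By (S2), it joins \(o\) to distance \(r\) with
probability at least \(c\). Letting \(R\to\infty\) and then \(r\to\infty\)
gives \(\phi^{\rm w}_{G,p_2,q}(|K_o|=\infty)\geq c\).
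\end{proof}

\section{Monotonic two-ghost inequality}

In this section \(G\) is unimodular of degree at most \(d\), the family
\(\mu\) is \(\eta\)-monotonic, and all clusters are almost surely finite under
every \(\mu_p\). The estimates below play the role of Hutchcroft's two-ghost
inequality \cite{HLocality}, which descends from \cite{AKN}. They are useful
only at typical parameters, but they need no independence. Put
\[
 g_z(\omega)=1-|K_z|^{-1/2},\qquad D(p)=\frac d{dp}\mu_p[g_o].
\]
Since \(g_o\) is increasing with values in \([0,1]\), the derivative exists
almost everywhere and \(\int_ID\leq1\).

\begin{lemma}[Merging bound]\label{lem:merge}
If \(D(p)\) exists, then for every coordinate \(i\),
\begin{equation}
 \sum_{z\in V}\Cov_p(g_z,\omega_i)\leq\frac{2D(p)}\eta.      \label{eq:ghost}
\end{equation}
If \(\omega\leq\omega'\) and a finite cluster \(C\) of \(\omega'\) is the
union of the \(\omega\)-clusters \(C_1,\dots,C_m\), of which \(C_1\) is a
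largest, then
\begin{equation}
 \sum_{j\geq2}|C_j|^{1/2}
 \leq2\sum_{z\in V}\bigl(g_z(\omega')-g_z(\omega)\bigr).     \label{eq:merge}
\end{equation}
\end{lemma}

\begin{proof}
All covariances in \eqref{eq:ghost} are nonnegative. In the site case, mass
transport gives \(\sum_z\Cov_p(g_z,\omega_o)=\sum_z\Cov_p(g_o,\omega_z)\). In
the bond case it gives
\(\sum_{e\ni o}\sum_z\Cov_p(g_z,\omega_e)=2\sum_e\Cov_p(g_o,\omega_e)\). Now
apply \eqref{eq:russo}.

Every term on the right of \eqref{eq:merge} is nonnegative, and the terms with
\(z\in C\) sum to \(\sum_j|C_j|^{1/2}-|C|^{1/2}\). By concavity,
\[
 |C|^{1/2}\leq|C_1|^{1/2}+\sum_{j\geq2}\frac{|C_j|}{2|C_1|^{1/2}}
 \leq|C_1|^{1/2}+\frac12\sum_{j\geq2}|C_j|^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}[Uniqueness in a fixed ball]\label{lem:unique}
If \(D(p)\) exists, then the \(\mu_p\)-probability that two distinct clusters
of size at least \(n\) meet \(B_R(o)\) is at most
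\(C(d,\eta,R)D(p)n^{-1/2}\).
\end{lemma}

\begin{proof}
Let \(\Lambda\) be the set of coordinates of the subgraph induced on
\(B_R(o)\). On the event in question, \eqref{eq:merge} gives
\(\sum_z(g_z(\omega\cup\Lambda)-g_z(\omega))\geq n^{1/2}/2\). For one
coordinate \(i\), the domination \(\mu_p\preceq\mu_p(\,\cdot\mid\omega_i=1)\)
gives
\[
 \mu_p\bigl[g_z(\omega\cup\{i\})-g_z(\omega)\bigr]
 \leq\mu_p[g_z\mid\omega_i=1]-\mu_p[g_z]
 \leq\eta^{-1}\Cov_p(g_z,\omega_i).
\]
By \eqref{eq:mono}, the law of \(\omega\cup\Lambda'\) has density at most
\(\eta^{-|\Lambda'|}\) with respect to \(\mu_p\) for every finite
\(\Lambda'\). Opening the coordinates of \(\Lambda\) one at a time therefore
yields
\[
 \mu_p\bigl[g_z(\omega\cup\Lambda)-g_z(\omega)\bigr]
 \leq\eta^{-|\Lambda|}\sum_{i\in\Lambda}\Cov_p(g_z,\omega_i).
\]
Sum over \(z\), and use \eqref{eq:ghost} and Markov's inequality.
\end{proof}

\section{Resampling inside a sprinkling}

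The next lemma is a noise-sensitivity estimate in the spirit of \cite{BKS}.
Its proof combines the sequential encoding of a monotonic measure
\cite{GG,DRT}, binary expansion \cite{BKKKL}, and the hypercontractive
argument of \cite{KKL}. What matters for us is that one configuration \(\xi\)
contains every resampled configuration.

\begin{lemma}[Resampling]\label{lem:resample}
Let \(\mu\) be \(\eta\)-monotonic, let \(0<\gamma\leq1\), and let
\(p,p+\gamma\in I\). There is a probability space carrying a sigma-field
\(\cG\) and configurations \(\omega\leq\xi\) with the following properties.
The law of \(\omega\) is \(\mu_p\). The configuration \(\xi\) is
\(\cG\)-measurable, and its law is dominated by \(\mu_{p+\gamma}\). Every
measurable increasing \(f\) with values in \([0,1]\) satisfies
\begin{equation}
 \Var\bigl(\mathbb E[f(\omega)\mid\cG]\bigr)
 \leq\Bigl(\sum_ic_i\Bigr)\Bigl(\sup_ic_i\Bigr)^{\eta\gamma/4},
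 \qquad c_i:=\frac2\eta\Cov_p(f,\omega_i).                   \label{eq:noise}
\end{equation}
\end{lemma}

\begin{proof}
Identify \(\cJ\) with \(\{1,2,\dots\}\) and put
\(\pi_i(\sigma)=\mu_p(\omega_i=1\mid\omega_{<i}=\sigma)\). For
\(u\in[0,1]^{\cJ}\), define \(\Phi(u)\) recursively by
\[
 \Phi(u)_i=\one\{u_i>1-\pi_i(\Phi(u)_{<i})\}.
\]
The map \(\Phi\) is increasing by \eqref{eq:mono}. Let \((X_{ij})_{i,j\geq1}\)
be independent fair bits and put \(U_i=\sum_j2^{-j}X_{ij}\). Independently,
place each pair \((i,j)\) in a random set \(S\) with probability
\(\varepsilon=\eta\gamma/2\). Let \(U^+\) be obtained from \(U\) by setting
all bits indexed by \(S\) to one. Define
\[
 \omega=\Phi(U),\qquad \xi=\Phi(U^+),
\]
and let \(\cG\) be generated by \(S\) and the bits outside \(S\). Then
\(\omega\) has law \(\mu_p\), \(\xi\) is \(\cG\)-measurable, and
\(\omega\leq\xi\) for every value of the bits in \(S\).

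If \(j\) is the first index with \((i,j)\in S\), then
\(U_i^+-U_i\leq2^{1-j}\). Hence, for every \(u\),
\[
 \mathbb P(U_i\leq u<U_i^+)\leq\sum_{j\geq1}\varepsilon2^{1-j}=\eta\gamma.
\]
The variables \(U_i^+\) are independent, so
\(\mathbb P(\xi_i=1\mid\xi_{<i})\leq\pi_i(\xi_{<i})+\eta\gamma\). By
\eqref{eq:mono}, a coupling built one coordinate at a time places \(\xi\)
below a sample of \(\mu_{p+\gamma}\).

Regard \(h=f(\Phi(U))\) as a function of the bits, and let \(\nabla_{ij}h\) be
\(h\) minus its average over \(X_{ij}\). When all variables other than \(U_i\)
are fixed, \(h\) takes two values \(h_i^0\leq h_i^1\), separated by a single
threshold in \(U_i\). Flipping \(X_{ij}\) crosses this threshold with
probability at most \(2^{1-j}\). Thus
\(\|\nabla_{ij}h\|_1\leq2^{-j}\mathbb E[h_i^1-h_i^0]\). Moreover,
\[
 \mathbb E[h_i^1-h_i^0]
 =\mu_p\left[\frac{\Cov_p(f,\omega_i\mid\omega_{<i})}{\pi_i(1-\pi_i)}\right]
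 \leq\frac2\eta\,\mu_p\bigl[\Cov_p(f,\omega_i\mid\omega_{<i})\bigr]\leq c_i.
\]
The last step uses the law of total covariance: the conditional means of \(f\)
and \(\omega_i\) given \(\omega_{<i}\) are increasing, hence positively
correlated. So \(\|\nabla_{ij}h\|_1\leq2^{-j}c_i\).

The Bonami--Beckner inequality \cite[Chapter~9]{ODonnell} states that
\(\sum_T(1-\varepsilon)^{|T|}\widehat g(T)^2\leq\|g\|_{2-\varepsilon}^2\),
where \(\widehat g(T)\) are the Fourier--Walsh coefficients. It extends to
countably many bits by martingale convergence. Applying it to each
\(\nabla_{ij}h\), and using \(|\nabla_{ij}h|\leq1\), we obtain
\[
 \Var\bigl(\mathbb E[h\mid\cG]\bigr)
 =\sum_{T\neq\varnothing}(1-\varepsilon)^{|T|}\widehat h(T)^2
 \leq\sum_{i,j}\|\nabla_{ij}h\|_{2-\varepsilon}^2
 \leq\sum_{i,j}\|\nabla_{ij}h\|_1^{1+\varepsilon/2}.
\]
This proves \eqref{eq:noise}.
\end{proof}

\section{Nonunimodular random-cluster models}

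On a nonunimodular graph we measure clusters by their height, following
\cite{HNonunimodular,HLocality}. Let
\(\Delta(x,y)=|\operatorname{Stab}_yx|/|\operatorname{Stab}_xy|\) be the
modular function. It is invariant, it satisfies
\(\Delta(x,z)=\Delta(x,y)\Delta(y,z)\), and for diagonally invariant
\(F\geq0\) one has the tilted mass-transport principle
\cite[Section~2]{HNonunimodular}
\begin{equation}
 \sum_yF(o,y)=\sum_yF(y,o)\Delta(o,y).                       \label{eq:tmtp}
\end{equation}
On an edge, \(\Delta\) is a ratio of integers in \([1,d]\). If \(G\) is
nonunimodular, every \(x\) therefore has a neighbor \(y\) with
\(\log\Delta(x,y)\geq1/d\).

We use the Kozma--Nitzan inequality for the random-cluster model, proved by
Jiang, Lang and Sun \cite[Corollary~1]{JLS}. For the random-cluster measure
\(\phi\) of a finite graph with \(q\geq1\), a vertex \(x\), and vertex sets
\(A\neq\varnothing\) and \(B\), it states that
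\begin{equation}
 \phi(x\leftrightarrow B)\geq
 \phi(x\leftrightarrow A)\min_{y\in A}\phi(y\leftrightarrow B).
                                                             \label{eq:kn}
\end{equation}
Free finite-volume connection probabilities increase to their infinite-volume
values. Hence \eqref{eq:kn} holds for \(\phi^{\rm f}_{G,p,q}\) when \(A\) is
finite, and then for every \(A\) with an infimum in place of the minimum.

\begin{proposition}[Nonunimodular finite-size criterion]\label{prop:nonuni}
For all \(d\), \(q\geq1\), \(\theta>0\) and \(0<p<p'<1\) there is \(N_*\) such
that every nonunimodular transitive graph of degree at most \(d\) with
\(p_c^{\rm f}(G,q)>p'\) satisfies
\(\phi^{\rm f}_{G,p,q}(|K_o|\geq N_*)<\theta\).
\end{proposition}

\begin{proof}
Write \(\mu_r=\phi^{\rm f}_{G,r,q}\), take \(\eta\) from Lemma~\ref{lem:fk} on
\([p,p']\), and put \(\kappa=\eta(p'-p)\leq1/2\). Call \(\log\Delta(o,y)\) the
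height of \(y\), and let \(H\) be the maximal height in \(K_o\).

\textbf{Upward connections.} Put \(u(s)=\mu_{p'}(H\geq s)\) for \(s\geq0\). By
\eqref{eq:kn}, \(u(s+s')\geq u(s)u(s')\). By \eqref{eq:tmtp},
\[
 u(s)^n\leq u(ns)\leq e^{-ns}\mu_{p'}\Bigl[\sum_{y\in K_o}\Delta(o,y)\Bigr]
 =e^{-ns}\mu_{p'}\bigl[|K_o|\bigr].
\]
The last expectation is finite by (S1). Letting \(n\to\infty\) gives
\(u(s)\leq e^{-s}\).

The exponent improves at \(p\). Let \(\omega\sim\mu_p\), and let \(\zeta\) be
an independent Bernoulli configuration of density \(\kappa\). By
\eqref{eq:mono} and sequential coupling, the law of \(\omega\cup\zeta\) is
dominated by \(\mu_{p'}\). Given a nonempty increasing local event \(A\), let
\(T(\omega)\) be the least number of edges that must be opened to reach \(A\).
Then \(\mu_p[\kappa^T]\leq\mu_{p'}(A)\). With
\(c=\kappa/\log(1/\kappa)\leq1\), Jensen's inequality gives
\(\mu_p[e^{-\kappa T}]\leq\mu_{p'}(A)^c\). Lemma~\ref{lem:tilt} gives
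\(\mu_{p'}(A)\geq\mu_p^{-\kappa T}(A)=\mu_p(A)/\mu_p[e^{-\kappa T}]\). Thus
\(\mu_p(A)\leq\mu_{p'}(A)^{1+c}\), and taking increasing limits,
\begin{equation}
 \mu_p(H\geq s)\leq e^{-(1+c)s}.                             \label{eq:height}
\end{equation}

\textbf{Vertices above a fixed height.} For \(S\geq0\), let \(Z_S\) count the
vertices of \(K_o\) of height at least \(-S\). Fix \(s\geq1\) with
\(e^{-s}\leq\theta/8\), and put
\[
 L=\lceil d(S+s)\rceil,\qquad n_S=\lceil\kappa^{-L}\rceil d^{2L+1}.
\]
Each counted vertex starts a path of length \(L\) that ends at height at least
\(s\). If \(Z_S>n_S\), we can select \(\lceil\kappa^{-L}\rceil\) disjoint such
paths. One of them is \(\zeta\)-open with probability at least \(1/2\). Hence
\begin{equation}
 \mu_p(Z_S>n_S)\leq2u(s)\leq\theta/4.                        \label{eq:width}
\end{equation}

\textbf{Downward connections.} Call \(x\) high if at most \(n_0\) vertices
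\(y\in K_x\) have \(\Delta(x,y)\geq1\). A finite cluster contains at most
\(n_0\) high vertices, as one sees by considering the lowest of them. Let each
high \(x\) send unit mass to every \(y\in K_x\) with \(\log\Delta(x,y)<-S\).
By \eqref{eq:tmtp} and \eqref{eq:height},
\[
 \mu_p(Z_0\leq n_0,\ |K_o|>Z_S)\leq n_0\,\mu_p[e^H;H\geq S]
 \leq n_0(1+c^{-1})e^{-cS}.
\]
Choose \(S\) so that this is less than \(\theta/2\). Two uses of
\eqref{eq:width} then give \(\mu_p(|K_o|>n_S)<\theta\).
\end{proof}

\section{Monotonic snowballing}

Throughout this section and the next, \(G\) is a unimodular transitive graph
of degree at most \(d\), and \(\mu\) is an \(\eta\)-monotonic family on
\(I=[p_-,p_+]\). We assume that, for some \(a\in[\theta,1]\) and some integer
\(N\),
\begin{equation}
 \mu_{p_+}(|K_o|=\infty)=0,\qquad \mu_{p_+}(|K_o|\geq N)\leq1.01a.
                                                             \label{eq:standing}
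\end{equation}
The scale \(v\) is always taken larger than a constant depending only on
\(d,\eta,\theta,N\), and we write
\[
 \ell=\log v,\qquad\delta=\ell^{-3/4},\qquad\lambda=\ell^{-1/4},
 \qquad c_0=\eta/20.
\]

A \emph{\(v\)-kernel} is an invariant family \(b=(b_x)_{x\in V}\) of finitely
supported probability measures on \(V\) whose atoms are at most \(1/v\). By
mass transport, \(\sum_xb_x(z)=1\) for every \(z\). A cluster \(C\) is
\emph{\(t\)-heavy at \(x\)} if \(b_x(C)\geq t\). Put
\[
 M_b(x,y)=\max_C\min\{b_x(C),b_y(C)\},
\]
where \(C\) ranges over clusters. This is an increasing function of the
configuration, and \(M_b(x,y)\geq t\) says that one cluster is \(t\)-heavy at
both points. Our induction hypothesis is
\[
 \sP(p,v,t):\quad\text{some \(v\)-kernel \(b\) satisfies }
 \mu_p(M_b(x,y)\geq t)\geq\tfrac12\text{ for all adjacent }x,y.
\]
It is preserved when \(p\) increases or \(t\) decreases.

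\subsection{Influence bound}

A \emph{ramp} is a function
\[
 f^t_{x,y}=\min\{1,\delta^{-1}(M_b(x,y)-t+\delta)_+\},
\]
where \(b\) is a \(v\)-kernel. It satisfies
\(\one\{M_b(x,y)\geq t\}\leq f^t_{x,y}\leq\one\{M_b(x,y)\geq t-\delta\}\).

\begin{lemma}[Decorrelation of ramps]\label{lem:ramps}
Let \(\delta\leq\gamma\leq1\) and \([p,p+\delta+\gamma]\subseteq I\). Given
finitely many ramps \(f\) with weights \(w_f\geq0\), there is
\(r\in[p,p+\delta]\) such that the coupling of Lemma~\ref{lem:resample} with
parameters \(r,\gamma\) satisfies
\[
 \sum_fw_f\Var\bigl(\mathbb E[f(\omega)\mid\cG]\bigr)
 \leq v^{-c_0\gamma}\sum_fw_f.
\]
\end{lemma}

\begin{proof}
Normalize so that \(\sum_fw_f=1\). The function
\(r\mapsto\mu_r[g_o]+\sum_fw_f\mu_r[f]\) is nondecreasing with values in
\([0,2]\). We can thus choose \(r\in(p,p+\delta)\) at which every term is
differentiable and
\[
 D(r)+\sum_fw_f\frac d{dr}\mu_r[f]\leq\frac2\delta.
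\]
Let \(\omega\leq\omega'\) have only finite clusters. Let \(C\) attain the
maximum defining \(M_b(x,y)\) in \(\omega'\), and decompose it as in
Lemma~\ref{lem:merge}. Replacing \(C\) by \(C_1\) reduces each of its two
masses by at most
\[
 \min\{1,|C\setminus C_1|/v\}\leq v^{-1/2}\sum_{j\geq2}|C_j|^{1/2}.
\]
By \eqref{eq:merge}, every ramp therefore satisfies
\[
 f(\omega')-f(\omega)\leq2\delta^{-1}v^{-1/2}
 \sum_z\bigl(g_z(\omega')-g_z(\omega)\bigr).
\]
Take expectations under a monotone coupling of
\(\mu_r(\,\cdot\mid\omega_i=0)\) and \(\mu_r(\,\cdot\mid\omega_i=1)\), and
multiply by \(\Var_r(\omega_i)\). With \eqref{eq:ghost} this gives
\(\Cov_r(f,\omega_i)\leq8\eta^{-1}\delta^{-2}v^{-1/2}\) for every \(i\). By
\eqref{eq:noise} and \eqref{eq:russo}, the weighted sum of variances is at
most
\[
 4\eta^{-2}\delta^{-1}
 \bigl(16\eta^{-2}\delta^{-2}v^{-1/2}\bigr)^{\eta\gamma/4}
 \leq4\eta^{-2}\ell\,v^{-\eta\gamma/10}\leq v^{-c_0\gamma}.
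\]
The last step uses \(v^{c_0\gamma}\geq\exp(c_0\ell^{1/4})\).
\end{proof}

\begin{lemma}[Sharp threshold]\label{lem:boost}
Let \(b\) be a \(v\)-kernel, \(\delta\leq\gamma\leq1\), and
\([p,p+\delta+\gamma]\subseteq I\). If \(\mu_p(M_b(x,y)\geq t)\geq s>0\), then
\[
 \mu_{p+\delta+\gamma}(M_b(x,y)<t-\delta)\leq s^{-2}v^{-c_0\gamma}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ramps} to \(f=f^t_{x,y}\), whose mean is at least \(s\).
If \(M_b(x,y)<t-\delta\) in \(\xi\), then \(\mathbb E[f(\omega)\mid\cG]=0\).
Chebyshev's inequality and the domination of \(\xi\) finish the proof.
\end{proof}

\subsection{Chaining}

We join connections by a majority argument, a familiar device in coarse
graining. Given a \(v\)-kernel \(b\), put
\[
 Y(x)=b_x(\{z:|K_z|\geq N\}),
\]
and call \(x\) \emph{crowded} if \(Y(x)\geq1.2a\). The function \(Y(x)\) is
local and increasing. Opening one coordinate merges at most \(d+1\) clusters,
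so it changes \(Y(x)\) by at most \((d+1)N/v\). By \eqref{eq:conc} and
\eqref{eq:standing}, if \(p,p+\lambda\in I\), then
\begin{equation}
 \mu_p(x\text{ is crowded})
 \leq\exp\Bigl(-\frac{0.19\,\eta\lambda av}{(d+1)N}\Bigr)\leq v^{-3}.
                                                             \label{eq:crowded}
\end{equation}
Let \(t\geq0.6a\). A \(t\)-heavy cluster has at least \(0.6av\geq N\)
vertices, so at most one cluster is \(t\)-heavy at an uncrowded vertex. This
gives a deterministic \emph{chaining rule}: if \(x_0,\dots,x_m\) are uncrowded
and \(M_b(x_i,x_{i+1})\geq t\) for all \(i<m\), where \(m\geq1\), then a
single cluster is \(t\)-heavy at every \(x_i\).

\begin{lemma}[Snowballing]\label{lem:snowball}
Let \(b\) be a \(v\)-kernel, \(0.6a\leq t\leq1\), and \(p,p+\lambda\in I\).
Let \(X\) be an invariant locally finite graph on \(V\) that contains \(G\),
and whose balls of radius \(m\) have at least \(v^2\) vertices. Suppose that
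\(\mu_p(M_b(x,y)<t)\leq\varepsilon\) for every edge \(xy\) of \(X\), and that
\[
 (m+2)(\varepsilon+v^{-3})\leq\lambda/10.
\]
Then \(\sP(p,v^2,t-\lambda)\) holds.
\end{lemma}

\begin{proof}
Let \(b'_x\) be the average of \(b_z\) over \(z\in B^X_m(x)\). Since
\(\sum_zb_z(y)=1\) for all \(y\), this is a \(v^2\)-kernel. Let \(x,y\) be
adjacent in \(G\). The chaining rule and \eqref{eq:crowded} give
\(\mu_p(M_b(x,z)<t)\leq\lambda/10\) for all \(z\in B^X_m(x)\cup B^X_m(y)\). By
Markov's inequality, with probability at least \(7/10\) the vertex \(x\) is
uncrowded and \(M_b(x,z)\geq t\) for a fraction at least \(1-\lambda\) of the
points \(z\) in each ball. The unique \(t\)-heavy cluster at \(x\) then has
mass at least \(t(1-\lambda)\) under both \(b'_x\) and \(b'_y\).
\end{proof}

\section{The multiscale induction}

The hypothesis on dimension enters only through the following elementary
bound, whose constants do not depend on the degree.

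\begin{lemma}[Superlinear relative growth]\label{lem:growth}
If a transitive graph \(X\) is not one-dimensional, then
\(|B_R|\geq R^{5/4}|B_1|/16\) for all \(R\geq3\).
\end{lemma}

\begin{proof}
By transitivity and compactness, \(X\) contains a bi-infinite geodesic
\((x_i)_{i\in\mathbb Z}\). Fix \(r\). If every vertex were within distance
\(2r\) of it, then \(X\) would be one-dimensional. So some vertex \(y\) is at
distance exactly \(2r+1\) from the geodesic, and we may assume that \(x_0\) is
a closest point. The balls of radius \(r\) about \(y\), \(x_0\) and
\(x_{\pm(2r+1)}\) are disjoint and lie in \(B_{3r+1}(x_0)\). Hence
\(|B_{3r+1}|\geq4|B_r|\). Iterating from \(r=1\) gives \(|B_R|\geq4^i|B_1|\)
whenever \(R\geq3^{i+1}\). The claim follows because \(3^{5/4}<4\).
\end{proof}

\begin{proposition}[Squaring the scale]\label{prop:step}
Assume \eqref{eq:standing}, and suppose that \(G\) is not one-dimensional. If
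\([p,p+11\lambda]\subseteq I\) and \(t-6\lambda\geq0.6a\), then
\[
 \sP(p,v,t)\quad\Longrightarrow\quad\sP(p+10\lambda,v^2,t-6\lambda).
\]
\end{proposition}

\begin{proof}
Let \(b\) witness \(\sP(p,v,t)\) and write \(M=M_b\). Put
\[
 L=\exp(\ell^{2/3}),\qquad\Theta=\exp(2\ell^{1/2}),\qquad
 J=3\lceil\ell^{1/2}\rceil.
\]
For large \(v\), any fixed power of \(\ell\Theta\) is smaller than \(L\), and
any fixed power of \(L\) is smaller than
\(v^{c_0\lambda}=\exp(c_0\ell^{3/4})\).

\textbf{Connection graphs.} For \(0\leq j\leq J\), put \(p_j=p+2j\delta\) and
\(t_j=t-j\delta\). Then \(p_J\leq p+7\lambda\) and
\(t_J-\delta\geq t-4\lambda\). Define
\[
 U_j(x)=\{y:\mu_{p_j}(M(x,y)\geq t_j)\geq\tfrac12\}.
\]
This relation is symmetric, invariant, and increasing in \(j\). The set
\(U_j(x)\) contains \(x\) and its neighbors. It is finite, because clusters
are finite and \(b\) has bounded range. Let \(X_j\) be the graph in which
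\(x\) is adjacent to the other points of \(U_j(x)\). It is transitive and
contains \(G\), so it is not one-dimensional. Lemma~\ref{lem:boost} with
\(\gamma=\delta\) shows that, for \(j<J\),
\begin{equation}
 y\notin U_{j+1}(x)\quad\Longrightarrow\quad
 \mu_{p_j}(M(x,y)\geq t_j)<\ell^{-10}.                       \label{eq:far}
\end{equation}

\textbf{Fast-growth branch.} Suppose that balls of radius
\(m=\lceil L^2\rceil\) in \(X_J\) have at least \(v^2\) vertices. By
Lemma~\ref{lem:boost} with \(\gamma=\lambda\), each edge \(xy\) of \(X_J\)
satisfies
\[
 \mu_{p+9\lambda}(M(x,y)<t-4\lambda)\leq4v^{-c_0\lambda}.
\]
Lemma~\ref{lem:snowball} gives \(\sP(p+9\lambda,v^2,t-5\lambda)\), which is
enough.

\textbf{Slow-growth branch: choice of scales.} Now suppose that those balls
have fewer than \(v^2\) vertices. The product of the ratios
\(|U_{j+3}|/|U_j|\) over \(j=0,3,\dots,J-3\) is less than \(v^2\). Fix one such
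\(j\) with
\begin{equation}
 |U_{j+3}|\leq\Theta|U_j|.                                   \label{eq:plateau}
\end{equation}
Until the conclusion of the proof, balls and geodesics are taken in \(X_j\).
The radii \(3^i\lceil L\rceil\), \(0\leq i\leq J/3\), are at most \(L^2\). The
same pigeonhole argument therefore gives an integer \(R\in[L,L^2]\) with
\begin{equation}
 |B_{3R}|\leq\Theta|B_R|.                                    \label{eq:tripling}
\end{equation}
Let \(\widetilde b_x\) be the average of \(b_z\) over \(z\in B_R(x)\). This is
again a \(v\)-kernel. Put \(\tau=t_{j+1}\) and \(k=\lceil\ell^2\rceil\). Fix
\(x,y\) adjacent in \(G\), and consider the event
\[
 A=\{M_{\widetilde b}(x,y)\geq\tau-\lambda\}.
\]
We will prove that
\begin{equation}
 \mu_{p+9\lambda}(A\text{ holds \(k\)-robustly})\geq\tfrac12.\label{eq:goal}
\end{equation}
In the proof of \eqref{eq:goal}, the words heavy and crowded refer to \(b\).

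\textbf{Random geodesics.} Choose independent uniform points \(z\in B_R(x)\)
and \(z'\in B_R(y)\), and let \(\Pi\) be a uniform geodesic from \(z\) to
\(z'\). Write \(\mathbf Q\) for its law. It has at most \(4R\) vertices. We
bound its congestion by the averaging argument of \cite{BS}. Let each vertex
\(u\) send to \(w\) the sum, over \(u'\in B_{3R}(u)\), of the probability that
a uniform geodesic from \(u\) to \(u'\) visits \(w\). Each vertex sends at
most \(4R|B_{3R}|\), so it receives at most this much. Hence
\[
 \mathbf Q(w\in\Pi)\leq\frac{4R|B_{3R}|}{|B_R|^2}\qquad(w\in V).
\]
Since \(|B_1|=|U_j|\), Lemma~\ref{lem:growth} and
\eqref{eq:plateau}--\eqref{eq:tripling} give
\begin{equation}
 |U_{j+3}|\max_w\mathbf Q(w\in\Pi)\leq64\,\Theta^2R^{-1/4}\leq\ell^{-10}.
                                                             \label{eq:congestion}
\end{equation}

\textbf{Conditional connection probabilities.} Let \(\Pi'\) be an independent
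copy of \(\Pi\), and keep the letter \(\mathbf Q\) for their joint law. For
each ordered pair \((w,w')\), give both ramps \(f^{t_j}_{w,w'}\) and
\(f^{t_{j+1}}_{w,w'}\) the weight \(\mathbf Q(w,w'\in\Pi\cup\Pi')\). The total
weight is at most \(128R^2\). Apply Lemma~\ref{lem:ramps} at \(p_j\) with
\(\gamma=\lambda\). We obtain \(r\in[p_j,p_j+\delta]\) and a coupling
\((\omega,\xi,\cG)\) in which \(\omega\sim\mu_r\) and the law of \(\xi\) is
dominated by \(\mu_{p+9\lambda}\). Put
\[
 \sigma(w,w')=\mathbb P\bigl(M(w,w')\geq\tau\text{ in }\omega\mid\cG\bigr).
\]
Then
\[
 \mathbb E[f^{t_j}_{w,w'}(\omega)\mid\cG]\leq\sigma(w,w')
 \leq\mathbb E[f^{t_{j+1}}_{w,w'}(\omega)\mid\cG].
\]
If \(w'\in U_j(w)\), the left side has mean at least \(1/2\). If
\(w'\notin U_{j+3}(w)\), the right side has mean less than \(\ell^{-10}\), by
\eqref{eq:far} at index \(j+2\). Call \((w,w')\) \emph{exceptional} if
\[
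 w'\in U_j(w)\text{ and }\sigma(w,w')<\tfrac14,
 \qquad\text{or}\qquad
 w'\notin U_{j+3}(w)\text{ and }\sigma(w,w')>2\ell^{-10}.
\]
Let \(\beta\) be the \(\mathbf Q\)-probability that \(\Pi\cup\Pi'\) contains
an exceptional pair or a vertex that is crowded in \(\xi\). This is a
\(\cG\)-measurable random variable. Chebyshev's inequality,
Lemma~\ref{lem:ramps} and \eqref{eq:crowded} give
\[
 \mathbb E\beta\leq128R^2\ell^{20}v^{-c_0\lambda}+8Rv^{-3}
 \leq\tfrac12\ell^{-10}.
\]
Thus \(\beta\leq\ell^{-10}\) with probability at least \(1/2\). Robust
occurrence is an increasing event. To prove \eqref{eq:goal}, it therefore
suffices to show that \(A\) holds \(k\)-robustly at \(\xi\) whenever
\(\beta\leq\ell^{-10}\).

\textbf{Deleting \(k\) coordinates.} Fix such an outcome of \(\cG\), and let
\(W\) be any set of at most \(k\) coordinates. Let \(V_W\) be the set of their
endpoints in the bond case, and \(W\) itself in the site case. Then
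\(|V_W|\leq2k\). Call a vertex \(w\) of \(\Pi\) \emph{broken} if there is
\(w'\in\Pi\cap U_j(w)\), possibly equal to \(w\), such that \((w,w')\) is not
exceptional and \(M(w,w')<\tau\) in \(\xi\setminus W\). Put
\[
 \nu(w)=\mathbf Q(w\text{ is the first broken vertex of }\Pi),
 \qquad\alpha=\sum_w\nu(w).
\]
We show that \(\alpha\) is small.

A cluster of \(\omega\) that avoids \(V_W\) is connected in
\(\xi\setminus W\). So if \(w\) is broken, with witness \(w'\), then every
cluster of \(\omega\) that is \(\tau\)-heavy at both \(w\) and \(w'\) meets
\(V_W\). Given \(\cG\), such a cluster exists with probability
\(\sigma(w,w')\geq1/4\). Define
\[
 H_u=\{w:b_w(K_u(\omega))\geq\tau\}.
\]
We have shown that \(\sum_{u\in V_W}\mathbb P(w\in H_u\mid\cG)\geq1/4\)
whenever \(\nu(w)>0\). If \(\alpha>0\), some \(u\in V_W\) therefore has
\(\mathbb E[\nu(H_u)\mid\cG]\geq\alpha/(8k)\). Any two points of \(H_u\) share
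a \(\tau\)-heavy cluster of \(\omega\). Hence, by Jensen's inequality,
\begin{equation}
 \Bigl(\frac\alpha{8k}\Bigr)^2\leq\mathbb E[\nu(H_u)^2\mid\cG]
 \leq\sum_{w,w'}\nu(w)\nu(w')\sigma(w,w').                   \label{eq:second}
\end{equation}
Pairs with \(w'\in U_{j+3}(w)\) contribute at most \(\ell^{-10}\) to this sum,
by \eqref{eq:congestion} and \(\nu(w')\leq\mathbf Q(w'\in\Pi)\). Exceptional
pairs contribute at most \(\beta\), since \(\nu(w)\nu(w')\) is the probability
that \(w\) and \(w'\) are the first broken vertices of \(\Pi\) and \(\Pi'\).
The remaining pairs contribute at most \(2\ell^{-10}\). Thus
\(\alpha\leq16k\ell^{-5}\), and in particular \(\alpha+\beta\leq\lambda/2\).

With \(\mathbf Q\)-probability at least \(1-\lambda/2\), the path \(\Pi\)
therefore has no exceptional pair, no broken vertex, and no vertex crowded in
\(\xi\). Its vertices are then also uncrowded in \(\xi\setminus W\). By the
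chaining rule, each of its two ends has a unique \(\tau\)-heavy cluster of
\(\xi\setminus W\), and these clusters coincide.

For a cluster \(C\) of \(\xi\setminus W\), let \(P_x(C)\) be the fraction of
points of \(B_R(x)\) at which \(C\) is the unique \(\tau\)-heavy cluster, and
define \(P_y(C)\) likewise. Both families sum to at most one, and we have
shown that
\[
 \sum_CP_x(C)P_y(C)\geq1-\lambda/2.
\]
So some \(C\) has \(P_x(C)\geq1-\lambda/2\). The other clusters contribute at
most \(\lambda/2\) to the sum, whence \(P_y(C)\geq1-\lambda\). This cluster
has mass at least \(\tau(1-\lambda)\geq\tau-\lambda\) under both
\(\widetilde b_x\) and \(\widetilde b_y\). Thus \(\xi\setminus W\in A\), and
\eqref{eq:goal} is proved.

\textbf{Conclusion.} The event \(A\) has finite witnesses, because
\(\widetilde b\) is finitely supported. By \eqref{eq:goal} and
Lemma~\ref{lem:robust},
\[
 \mu_{p+10\lambda}(M_{\widetilde b}(x,y)<\tau-\lambda)
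 \leq\exp(-\eta\ell^{7/4}/2)\leq v^{-3}
\]
for all adjacent \(x,y\). Apply Lemma~\ref{lem:snowball} to \(\widetilde b\)
with \(X=G\) and \(m=\lceil v^2\rceil\). It gives
\(\sP(p+10\lambda,v^2,\tau-2\lambda)\), and \(\tau-2\lambda\geq t-6\lambda\).
\end{proof}

\begin{proposition}[No long plateau]\label{prop:plateau}
Given \(d,\eta,\theta,N\) and the length \(|I|>0\), there is \(N'\geq N\) with
the following property. If \(G\) is not one-dimensional and
\eqref{eq:standing} holds, then \(\mu_{p_-}(|K_o|\geq N')<a\).
\end{proposition}

\begin{proof}
We choose a large integer \(v\), and then \(N'\), in terms of the given
quantities. Suppose that \(\mu_{p_-}(|K_o|\geq N')\geq a\). Then
\begin{equation}
 a\leq\mu_r(|K_o|\geq N')\leq\mu_r(|K_o|\geq N)\leq1.01a\qquad(r\in I).
                                                             \label{eq:flat}
\end{equation}
Choose \(r\) in the second quarter of \(I\) with \(D(r)\leq4/|I|\). Let
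\(b_x\) be uniform on \(B_v(x)\), so that \(b\) is a \(v\)-kernel. Define
\(Y'(x)\) like \(Y(x)\), with \(N'\) in place of \(N\).

By \eqref{eq:conc} with \(\gamma=r-p_-\geq|I|/4\), we have
\(\mu_r(Y(x)<0.9a)\leq1/20\) if \(v\) is large. By \eqref{eq:flat} and
Markov's inequality, \(\mu_r(Y(x)-Y'(x)>0.1a)\leq1/10\). For adjacent \(x,y\),
both \(Y'(x)\) and \(Y'(y)\) are therefore at least \(0.8a\) with probability
at least \(7/10\). By Lemma~\ref{lem:unique}, if \(N'\) is large, then with
probability at least \(9/10\) at most one cluster of size at least \(N'\)
meets \(B_{v+1}(x)\). Hence \(\sP(r,v,0.8a)\) holds.

Apply Proposition~\ref{prop:step} successively at the scales \(v_i=v^{2^i}\).
The corresponding values of \(\lambda\) satisfy
\[
 \sum_{i\geq0}(\log v_i)^{-1/4}\leq7(\log v)^{-1/4}.
\]
If \(v\) was chosen large enough, every parameter used stays in \(I\) and
every threshold stays above \(0.6a\). So \(\sP(p_+,v_i,0.6a)\) holds for all
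\(i\). For a witnessing kernel \(b^{(i)}\), invariance gives
\[
 \mu_{p_+}(|K_o|\geq0.6av_i)
 =\mu_{p_+}\bigl[b^{(i)}_o(\{z:|K_z|\geq0.6av_i\})\bigr]\geq0.3a.
\]
Letting \(i\to\infty\) contradicts \eqref{eq:standing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose \(m\geq1\) with \(1.01^m\theta>1\). Put \(N_0=1\), and let \(N_{i+1}\)
be the value of \(N'\) given by Proposition~\ref{prop:plateau} for \(N=N_i\)
and \(|I|=\rho/m\). Take \(N_*=N_m\).

Suppose that \(\mu_p(|K_o|\geq N_*)\geq\theta\) and that \(\mu_{p+\rho}\) has
no infinite cluster. Put \(r_i=p+(m-i)\rho/m\) and
\(a_i=\mu_{r_i}(|K_o|\geq N_i)\). Then
\(1\geq a_0\geq\dots\geq a_m\geq\theta\), so \(a_i\leq1.01a_{i+1}\) for some
\(i<m\). This contradicts Proposition~\ref{prop:plateau} on
\(I=[r_{i+1},r_i]\), with \(a=a_{i+1}\) and \(N=N_i\).
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
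We may assume that all the graphs have the same degree \(d\).

\par\noindent\textbf{1.} The first inequality in \eqref{eq:main} is
Lemma~\ref{lem:lsc}. The second follows from
\(\phi^{\rm f}\preceq\phi^{\rm w}\).

\par\noindent\textbf{2.} For the third, let \(p_c^{\rm f}(G,q)<p<p'<1\) and
put \(\theta=\frac12\phi^{\rm f}_{G,p,q}(|K_o|=\infty)>0\). Take \(\eta\) from
Lemma~\ref{lem:fk} on \([p,p']\). Let \(N_*\) be the larger of the constants
in Theorem~\ref{thm:criterion}, with \(\rho=p'-p\), and in
Proposition~\ref{prop:nonuni}. The event \(\{|K_o|\geq N_*\}\) is local, so it
has probability at least \(\theta\) under the free measure of some ball of
\(G\). For large \(n\) this is also a ball of \(G_n\). Free measures increase
with the graph, and hence
\[
 \phi^{\rm f}_{G_n,p,q}(|K_o|\geq N_*)\geq\theta.
\]

\par\noindent\textbf{3.} For such \(n\) we have
\(p_c^{\rm f}(G_n,q)\leq p'\), by Theorem~\ref{thm:criterion} if \(G_n\) is
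unimodular and by Proposition~\ref{prop:nonuni} otherwise. Letting
\(p'\downarrow p_c^{\rm f}(G,q)\) proves \eqref{eq:main}.

\par\noindent\textbf{4.} If \(G\) is amenable, the two ends of
\eqref{eq:main} agree, so both sequences converge to their common value.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let \(G_n\) be the standard Cayley graph of the free nilpotent group of class
\(n\) on two generators. The group is amenable and maps onto \(\mathbb Z^2\),
so \(G_n\) is not one-dimensional. Free groups are residually nilpotent, so
the girth tends to infinity and \(G_n\) converges to the \(4\)-regular tree.
We use the edge weight \(w=p/(1-p)\) as parameter, and take \(q\) large.

\textbf{The tree.} These computations are standard; compare \cite{Haggstrom}.
The free measure is Bernoulli percolation of density \(w/(w+q)\), so its
critical weight is \(q/2\). For the wired measure, consider a tree of depth
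\(m\) with three children at each internal vertex and all leaves identified.
The series and parallel laws reduce it to one edge of weight \(y_m\), where
\[
 y_0=\infty,\qquad y_{m+1}=\Bigl(1+\frac{wy_m}{q+w+y_m}\Bigr)^3-1.
\]
If \(w=3q^{1/3}\leq q\), then \(y_m\geq q\) implies
\(y_{m+1}\geq(w/3)^3=q\). The root is thus joined to the leaves with
probability \(y_m/(y_m+q)\geq1/2\) for every \(m\). So the wired critical
weight is at most \(3q^{1/3}\).

It remains to show that the critical weight of \(G_n\) lies in
\([q^{0.4},q^{0.6}]\) for large \(n\). By monotonicity in the graph, the mean
density of open edges under \(\phi^{\rm f}\) is the limit of the mean
densities under the free measures of F{\o}lner sets \(\Lambda\).

\textbf{Lower bound.} Let \(w=q^{0.45}\), and suppose that the girth exceeds
\(20\). A connected subgraph on \(s\) vertices has at most \(2s\) edges, and
is a tree if \(s\leq20\). It therefore has at most \(2.1(s-1)\) edges. So a
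configuration on \(\Lambda\) with \(j\) open edges has at most
\(q^{0.45j-j/2.1}\leq q^{-0.02j}\) times the weight of the empty
configuration. There are \(2^{|E(\Lambda)|}\) configurations, so for large
\(q\) the limiting density is at most \(1/8\). Each generator labels half of
the edges, so every edge is open with probability at most \(1/4\).

Let \(F\) count the open edges on a fixed self-avoiding path of length \(m\).
Tilting the measure of weight \(q^{0.4}\) by \(e^{sF}\), with
\(0\leq s\leq0.05\log q\), keeps all edge weights at most \(q^{0.45}\). The
tilted mean of \(F\) is therefore at most \(m/4\). Integrating as in
Lemma~\ref{lem:tilt}, we find that at weight \(q^{0.4}\) the path is open with
probability at most \(q^{-0.05\cdot3m/4}\leq4^{-m}\). Counting paths excludes
an infinite cluster.

\textbf{Upper bound.} Let \(w=q^{0.55}\). The generators have infinite order,
so every finite nonempty set has at least four boundary edges. A configuration
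on \(\Lambda\) with \(j\) closed edges thus has at most
\(j/2+|\partial_E\Lambda|/4\) clusters. Its weight is at most
\(q^{-0.05j+|\partial_E\Lambda|/4}\) times that of the full configuration. For
large \(q\), the limiting density is therefore at least \(7/8\), and the
expected open degree of \(o\) is at least \(7/2\).

Fix \(N\) and suppose that the girth exceeds \(N\). Clusters with fewer than
\(N\) vertices are then trees, with average degree less than two. Mass
transport gives
\[
 \tfrac72\leq2+2\,\phi^{\rm f}(|K_o|\geq N),
\]
so \(\phi^{\rm f}(|K_o|\geq N)\geq3/4\). By Theorem~\ref{thm:criterion}, there
is an infinite cluster at weight \(q^{0.6}\) for all large \(n\).
\end{proof}

\end{document}
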